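\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\Tb}{\mathbb T}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Sb}{\mathbb S}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Pref}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Tc}{\mathcal T}
\newcommand{\vz}{\boldsymbol z}
\newcommand{\dd}{\,\mathrm d}

\theoremstyle{definition}
\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A short long-time derivation of the Boltzmann equation]{Hilbert's sixth problem: a short long-time derivation of the Boltzmann equation on the torus}
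\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of the theorem of Deng, Hani and Ma that a dilute hard sphere gas on the torus follows the Boltzmann equation for as long as the solution stays regular. We obtain their full quantitative statement: a power rate in $L^1$, for up to $|\log\eps|$ particles, up to times of order $(\log|\log\eps|)^{1/2}$. The proof is the same in every dimension $d\geq2$. It works with Lanford's backward trees, and uses no molecules, no cutting algorithm, no truncated dynamics and no bound on the number of collisions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Hilbert's sixth problem and the kinetic limit}
Part of Hilbert's sixth problem is to pass from Newton's laws to the equations of fluids, with Boltzmann's equation as the intermediate description. The passage from Boltzmann to fluids involves many mean free times. The passage from Newton to Boltzmann must therefore be justified over many mean free times as well.

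Lanford \cite{Lan75} justified it for a fraction of one mean free time; see \cite{CIP94,GST14,PS17,BGSS23} for refinements. The time restriction was removed by Deng, Hani and Ma, first on $\Rb^d$ \cite{DHM24} and then on $\Tb^2$ and $\Tb^3$ \cite{DHM25}; see \cite{BGSS26} for an exposition. They encode collision histories by diagrams called molecules, and estimate these by an elaborate cutting algorithm. The periodic proof takes over the argument of \cite{DHM24} and adds further algorithms and integral estimates. The cutting algorithm is revisited in \cite{BC26} and adapted to repulsive potentials in \cite{DJW26}. The periodic problem for $d\geq4$ is the subject of \cite{Hua26}.

The work closest to ours in method is the OpenAI preprint \cite{OAI26}, which treats stable potentials on $\Rb^3$ without molecules. It combines an expansion in interaction components on a fine time mesh with an exposure argument. It proves convergence for a fixed number of particles on a fixed time interval, without a rate.

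The purpose of this paper is to prove the main theorem of \cite{DHM25}, with all its quantitative content, by a short argument. No result of the long-time works above is used. The inputs are the almost everywhere existence of the hard sphere flow and the classical flux formula for its invariant measure.

\subsection{From Newton to Boltzmann}
\subsubsection{The hard sphere dynamics}
Let $\Tb^d=\Rb^d/\Zb^d$ with $d\geq 2$, and let $|x|_\Tb$ be the distance from $x$ to $0$. We write $z=(x,v)\in\Tb^d\times\Rb^d$, $[k]=\{1,\dots,k\}$ and $\vz_H=(z_i)_{i\in H}$.

\begin{definition}[The hard sphere dynamics]
The \textbf{non-overlapping domain} $\Dc_N$ is the set of $(z_1,\dots,z_N)$ with $|x_i-x_j|_\Tb\geq\eps$ for $i\neq j$. Particles move freely until $x_i-x_j=\eps\omega$ for some pair and some $\omega\in\Sb^{d-1}$. At such a \textbf{collision}, $(v_i,v_j)$ is replaced by
\[
\big(v_i-((v_i-v_j)\cdot\omega)\omega,\ v_j+((v_i-v_j)\cdot\omega)\omega\big).
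\]
We call $|(v_i-v_j)\cdot\omega|$ the \textbf{impulse} of the collision.
\end{definition}

We use the following classical fact \cite{Ale75,CIP94}. Outside a null set the flow exists for all times, and a bounded time interval contains finitely many collisions, none of them grazing or simultaneous. The flow preserves Lebesgue measure and kinetic energy. Note also that $\Dc_N$ is empty unless $N\leq C\eps^{-d}$.

\subsubsection{The grand canonical ensemble}
\begin{definition}[The ensemble]
Let $\alpha>0$, let $\mu=\alpha\eps^{-(d-1)}$, and let $n_0$ be a probability density on $\Tb^d\times\Rb^d$. The initial configuration has the law
\[
\frac1{\mathcal Z}\frac{\mu^N}{N!}\,n_0^{\otimes N}\one_{\Dc_N}\dd z_1\cdots\dd z_N,\qquad N\geq0,
\]
where $\mathcal Z$ normalizes the total mass to $1$. The \textbf{correlation functions} $f_s(t)$ are defined by $f_0=1$ and
\begin{equation}\label{eq.cor}
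\int\phi\,f_s(t)=\mu^{-s}\,\Eb\sum_{i_1,\dots,i_s\ \mathrm{distinct}}\phi\big(z_{i_1}(t),\dots,z_{i_s}(t)\big).
\end{equation}
\end{definition}

Let $\chi(x)$ be the indicator that no particle of the initial configuration is centered within distance $\eps$ of $x$. Directly from the definition,
\begin{equation}\label{eq.initial}
f_s(0,\vz)=n_0^{\otimes s}(\vz)\,\one_{\Dc_s}(\vz)\,\Eb\prod_{i=1}^s\chi(x_i)\leq n_0^{\otimes s}(\vz).
\end{equation}
Since $N$ is conserved, it follows that $\|f_s(t)\|_{L^1}\leq1$ for all $t$, and that $\Pb(N\geq s)\leq\mu^s/s!$.

\subsubsection{The Boltzmann equation}
We consider solutions, in the mild sense, of
\begin{equation}\label{eq.boltz}
(\partial_t+v\cdot\nabla_x)n=\alpha\int_{\Rb^d}\int_{\Sb^{d-1}}((v-w)\cdot\omega)_+\big(n(v')n(w')-n(v)n(w)\big)\dd\omega\dd w,\qquad n(0)=n_0,
\end{equation}
where $v'=v-((v-w)\cdot\omega)\omega$ and $w'=w+((v-w)\cdot\omega)\omega$.

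\subsubsection{The main result}
\begin{mainthm}\label{th.main}
Let $d\geq2$ and $\beta>0$. There are $\theta=\theta(d)>0$ and $c_0=c_0(d,\beta)>0$ such that the following holds for all $\eps$ small enough in terms of $(d,\beta)$. Suppose that
\begin{equation}\label{eq.loglog}
\max(1,\alpha)\max(1,A)\max(1,t_{\mathrm{fin}})\leq c_0(\log|\log\eps|)^{1/2},
\end{equation}
and that \eqref{eq.boltz} has a solution on $[0,t_{\mathrm{fin}}]$ with
\begin{equation}\label{eq.decay}
\sup_{0\leq t\leq t_{\mathrm{fin}}}\big\|e^{2\beta|v|^2}n(t)\big\|_{L^\infty}\leq A,\qquad\big\|e^{2\beta|v|^2}\nabla_xn_0\big\|_{L^\infty}\leq A.
\end{equation}
Then for all $t\in[0,t_{\mathrm{fin}}]$ and $s\leq|\log\eps|$,
\begin{equation}\label{eq.main}
\big\|f_s(t)-n(t)^{\otimes s}\one_{\Dc_s}\big\|_{L^1}\leq\eps^\theta.
\end{equation}
\end{mainthm}

\begin{remark}
For $d\in\{2,3\}$ this is Theorem 1 of \cite{DHM25}, where \eqref{eq.loglog} is written with the symbol $\ll$. The two fluid limits in \cite{DHM25} are deduced there from this theorem and known hydrodynamic limits. We do not repeat that deduction.
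\end{remark}

\subsection{Ideas of the proof}
\subsubsection{A logarithmic gain is enough}
Following \cite{DHM24}, we cut $[0,t]$ into $L$ short layers. At the end of each layer we subtract a factorized state, and only the resulting correlation errors, in the sense of \cite{PS17}, are expanded further into the past. Inside a layer we use Lanford's trees. A sign-reversing involution removes every tree that neither meets another trajectory nor continues into the next layer.

If at most $m$ lines cross each interface between layers, the expansion loses a factor $C^{Lm}$. If some interface is crossed by $m$ lines, the cancellation forces about $m$ distinct lines to have an accidental encounter. Since $L$ is a small multiple of $\log|\log\eps|$, it suffices to gain $|\log\eps|^{-c}$ for each of these lines, together with one overall power of $\eps$. Recollisions are never enumerated; they are left to the flow.

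\subsubsection{Many encounters}
We regard the trees as random, each branching choosing its parent uniformly. A branching is unlikely to choose a line that has just branched, or one of a small number of lines that have a close neighbor. This produces many disjoint subtrees that are born away from all other lines. Such a subtree influences nothing until its first encounter. Revealing the subtrees in the order of these encounters gains a power of $\eps$ for each.

It remains to exclude that many lines have close neighbors at the same time. For this we use the state at that time as the integration variable and run the trees forward. We must then specify which collisions are branchings. Their ranks among all collisions may be huge, so we record instead the impulse accumulated before each branching. A virial inequality bounds it polynomially.

\subsubsection{Truncation}
The expansion in each layer is stopped after a prescribed number of branchings. We bound the remainder configuration by configuration, by completing each of its terms with true backward clusters. The bound involves only correlation functions of higher but finite order at the previous interface, and this closes an induction on the layers.

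\subsubsection{Origin of the ingredients}
Time layering and the retention of the history of correlation errors are due to \cite{DHM24}. Thresholds that grow rapidly from layer to layer are used in \cite{BGS16,DHM24}.

Several other ideas used here appear in \cite{OAI26}, and we claim no priority for them:
\begin{itemize}
\item one Gaussian budget for all layers, leading to the small parameter $t/\sqrt L$ (Lemma \ref{lem.gauss});
\item a separate phase volume estimate for crowded configurations (Lemma \ref{lem.crowd});
\item successive exposure of disjoint subtrees, hiding two branches at a scattering and one at a crossing (Lemma \ref{lem.families});
\item cancellation of isolated trajectories, and the occupancy bound for the initial errors (Section \ref{sec.proof}).
\end{itemize}
What we add is a way to carry out this strategy for hard spheres directly on Lanford's trees, with quantitative bounds. The tools for this are the truncation in Proposition \ref{prop.layer}, the impulse labels in Lemma \ref{lem.crowd}, and the random choice of parents in Section \ref{sec.conclusion}.

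These tools have their own antecedents. Backward clusters are studied in \cite{APST15}. For the pathwise and the inclusion--exclusion forms of Lanford's series, see \cite{PS15} and \cite{GG21}. Integration over relative translations of clusters is taken from \cite{BGSS23}, and our labels are a variant of the recollision indices of \cite{BGSS23b}. Virial bounds on impulses go back to \cite{Vas79,Ill89}; see also \cite{Ser21}. Lemma \ref{lem.one} is a form of the usual recollision estimate \cite{GST14,BGS16}.

\subsection{Plan for the rest of this paper}
Section \ref{sec.hist} defines histories. Section \ref{sec.int} contains the integral estimates and the expansion in one layer, and states the main estimate, Proposition \ref{prop.main}. That proposition is proved in Section \ref{sec.enc}, and Theorem \ref{th.main} in Section \ref{sec.proof}.

\section{Histories and associated notions}\label{sec.hist}

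\subsection{Parameters}
We may assume $A\geq1$. Put $\lambda=|\log\eps|$ and $T=\max(1,t_{\mathrm{fin}})$. Fix $t\in(0,t_{\mathrm{fin}}]$; the case $t=0$ is treated at the very end.

Large constants $C$ depend only on $(d,\beta)$, and small constants $c\in(0,1/2)$ only on $d$. Both may change from line to line. We choose $\kappa>0$ small in terms of these constants, set $c_0=\kappa^2$, and finally take $\eps$ small. Define
\[
L=\big\lceil(\max(1,\alpha)AT/\kappa)^2\big\rceil,\qquad\tau=t/L,\qquad\tau_*=T/L,
\]
\[
B_L=\lceil\lambda\rceil^4,\qquad B_{\ell-1}=B_\ell^8\quad(1\leq\ell\leq L),\qquad K=B_0.
\]
By \eqref{eq.loglog},
\begin{equation}\label{eq.param}
\alpha A\tau_*\sqrt L\leq\kappa,\qquad\alpha,\,A,\,T,\,\tau_*^{-1}\leq L\leq\kappa\log\lambda,\qquad\lambda^4\leq K\leq e^{\sqrt\lambda}.
\end{equation}
Thus $C^L$ is at most a small power of $\lambda$, and $K^C=\eps^{-o(1)}$. The $i$-th \textbf{layer} is the time interval $[(i-1)\tau,i\tau]$.

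\subsection{Frames and histories}
Histories are constructed backward in time. When we speak of them, the words \emph{before}, \emph{after}, \emph{until} and \emph{first} refer to this order of construction, unless we say that we run forward.

\begin{definition}[Frames]
A \textbf{frame} of height $\ell\in[L]$ with $k\geq1$ roots consists of the following data.
\begin{enumerate}
\item \emph{Lines.} We are given integers $b_\ell,\dots,b_1\geq0$, with sum $b$. The \textbf{size} is $S=k+b$, and the elements of $[S]$ are called \textbf{lines}. The first $k$ are the \textbf{roots}, the next $b_\ell$ are born in layer $\ell$, the next $b_{\ell-1}$ in layer $\ell-1$, and so on.
\item \emph{Active lines.} We are given sets of lines $H_\ell=[k],H_{\ell-1},\dots,H_0$. The lines \textbf{active} in layer $i$ are those of $H_i$ and, from their birth on, those born in layer $i$. We require that $H_{i-1}$ consists of lines active in layer $i$, and that $b_i=0$ if $H_i=\varnothing$.
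\item \emph{Types.} We are given a subset $J_i\subseteq H_i$ for each $i\in[\ell]$.
\end{enumerate}
\end{definition}

\begin{definition}[Histories]\label{def.hist}
A \textbf{history} $\pi$ on a frame consists of root states $\vz=(z_1,\dots,z_k)$ at time $\ell\tau$ and of \textbf{steps} $(t_j,a_j,\omega_j,w_j)$, $j\in[b]$. Step $j$ creates its \textbf{child}, the line $k+j$. The times satisfy $t_1>\dots>t_b$, with $t_j$ inside the layer in which the child is born. The \textbf{parent} $a_j$ is one of the $M_j$ lines active just before step $j$; the number $M_j$ depends only on the frame. Finally $\omega_j\in\Sb^{d-1}$ and $w_j\in\Rb^d$. Trajectories are constructed as follows.
\begin{enumerate}
\item \emph{Motion.} In layer $i$ the lines of $J_i$ are \textbf{real}, those of $H_i\setminus J_i$ are \textbf{ghosts}, and a child has the type of its parent. Between steps the real lines follow their joint backward hard sphere flow. Ghosts move freely, and so do lines that are no longer active.
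\item \emph{Steps.} Let $(x,v)$ be the state of $a_j$ on reaching time $t_j$, and put
\[
u_j=w_j-v,\qquad\sigma_j=u_j\cdot\omega_j.
\]
The child is placed at $x+\eps\omega_j$. If $\sigma_j\leq0$ (a \textbf{loss}), parent and child continue with velocities $v$ and $w_j$. If $\sigma_j>0$ (a \textbf{gain}), they continue with $v+\sigma_j\omega_j$ and $w_j-\sigma_j\omega_j$.
\item \emph{Admissibility.} We keep only histories in which real lines never overlap one another and their flow is well defined.
\end{enumerate}
We write $\pi(t')$ for the state at time $t'$ of all lines created so far, active or not, and set
\[
\Sigma=\prod_{j=1}^b\sigma_j,\qquad E=\sum_{i=1}^k|v_i|^2+\sum_{j=1}^b|w_j|^2.
\]
By conservation of energy, $E$ is the sum of the squared speeds in $\pi(0)$. The measure $\mathrm d\pi_{\vz}$ is counting measure in the parents times Lebesgue measure in $(t_j,\omega_j,w_j)_{j\in[b]}$, and $\mathrm d\pi=\mathrm d\pi_{\vz}\dd\vz$.
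\end{definition}

A \textbf{one-layer history} is a history of height $1$, translated in time when needed. It is \emph{real} if $J_1=[k]$ and \emph{ghost} if $J_1=\varnothing$. The \textbf{tree} of a root consists of that root and its descendants.

\begin{definition}[Encounters]
Two lines active in the same layer have an \textbf{encounter} at a time $t'$ of that layer if their distance is at most $\eps$, or at most $2\eps$ when $t'=0$. The contact of a child with its parent at the instant of birth is not counted. We let $\Ec_m$ be the set of histories in which at least $m$ distinct lines take part in encounters.
\end{definition}

\section{Treating the integrals}\label{sec.int}

\subsection{Four elementary estimates}
The first is the usual change of variables behind Lanford's series; see \cite{CIP94,Sim14}.

\begin{lemma}\label{lem.jac}
Fix a frame and a time $t^*$. Consider histories stopped at $t^*$ after a given number $b'$ of steps, with $\Sigma$ and $\mathrm d\pi$ referring to these steps only. For measurable $\Psi\geq0$,
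\[
\eps^{(d-1)b'}\int\Psi\,|\Sigma|\dd\pi=\int\sum_{\pi:\ \pi(t^*)=\vz'}\Psi(\pi)\dd\vz'.
\]
\end{lemma}

\begin{proof}
Between steps the motion is injective and preserves volume. This proves the case $b'=0$. For $b'\geq1$, fix $t_{b'}$ and use the induction hypothesis to replace the roots and the earlier steps by the state $\vz''$ just before step $b'$. Then $\eps^{d-1}|\sigma_{b'}|\dd\vz''\dd\omega_{b'}\dd w_{b'}$ is the flux measure on the hypersurface where child and parent touch, and scattering preserves it. By the flux formula, a volume preserving flow issued from a hypersurface carries flux measure times $\mathrm dt_{b'}$ to Lebesgue measure, counted with multiplicity.
\end{proof}

For a given frame, define the \textbf{reference measure} $\Pref$ as the following product measure. Root positions, parents and the $\omega_j$ are uniform. Root velocities and the $w_j$ have probability density proportional to $e^{-\beta|v|^2/2}$. The ordered times have density $\prod_ib_i!\,\tau_*^{-b_i}$. The total mass is $(\tau/\tau_*)^b\leq1$. Functions of histories are set to zero on inadmissible data.

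\begin{lemma}\label{lem.gauss}
(1) For one-layer histories and $\beta+\beta/L\leq\beta'\leq2\beta$,
\[
\int(2A\alpha)^b|\Sigma|\,e^{-\beta'E}\dd\pi_{\vz}\leq2^k(C\kappa)^b\,e^{-(\beta'-\beta/L)\sum_{i\leq k}|v_i|^2}.
\]
This also holds for ghost histories with $\eps$ replaced by $0$.

(2) For every frame and every $\Psi\geq0$,
\[
\int\alpha^b(2A)^S|\Sigma|\,e^{-\beta E}\,\Psi\dd\pi\leq A^k\,C^{\sum_i|H_i|}(C\kappa)^b\Big(\int\Psi^2\dd\Pref\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix everything except the parents; this fixes $E$. Whatever the earlier parents are, the average of $\sigma_j^2$ over $a_j$ is at most $2|w_j|^2+2E/M_j\leq2(1+|w_j|^2)(1+E/M_j)$. Within a layer $M_j$ increases by one at each step. Hence, with $y=\beta/(2L)$,
\[
\prod_{j\text{ in layer }i}\Big(1+\frac E{M_j}\Big)\leq\frac{(b_i+E)^{b_i}}{b_i!}\leq y^{-b_i}e^{y(b_i+E)},\qquad\frac1{b_i!}\prod_{j\text{ in layer }i}M_j\leq2^{|H_i|+b_i}.
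\]
Averaging over $a_b,\dots,a_1$ in turn, we get for a frame of height $\ell$
\begin{equation}\label{eq.avg}
\operatorname{avg}\Sigma^2\leq(CL)^b\,e^{\beta\ell E/(2L)}\prod_j(1+|w_j|^2).
\end{equation}
For (1), the number of choices of parents times the volume of the times is at most $2^{k+b}\tau_*^b$. Take the square root of \eqref{eq.avg} with $\ell=1$, integrate in $(\omega_j,w_j)$, and use \eqref{eq.param}.

For (2), we have $\mathrm d\pi\leq C^{b+\sum_i|H_i|}\tau_*^b\,e^{\beta E/2}\dd\Pref$. Moreover $\int\Sigma^2e^{-\beta E}\dd\Pref\leq(CL)^b$ by \eqref{eq.avg}. The Cauchy--Schwarz inequality and \eqref{eq.param} give the claim.
\end{proof}

At a step, the new velocity of the child minus the old velocity of the parent, the change in the parent's velocity at a gain, and the new relative velocity are each given by one of the maps
\begin{equation}\label{eq.Delta}
\Delta(\omega,u)=u,\qquad u-(u\cdot\omega)\omega,\qquad(u\cdot\omega)\omega,\qquad u-2(u\cdot\omega)\omega.
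\end{equation}

\begin{lemma}\label{lem.tube}
Let $\gamma:I\to\Tb^d$ be $K^3$-Lipschitz on an interval $I\subseteq[0,T]$, and let $0<\rho\leq h_0\leq1$.
\begin{enumerate}
\item The $\rho$-neighborhood of $\gamma(I)$ has volume at most $K^C\rho^{d-1}$.
\item Let $\Delta$ be one of the maps \eqref{eq.Delta}. The set of $(\omega,u)$ with $|u|\leq2K$ such that $|\gamma(h)-h\Delta(\omega,u)|_\Tb\leq\rho$ for some $h\in I$, $h\geq h_0$, has measure at most $K^C(\rho/h_0)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A grid of spacing $\rho$ in $I$ gives (1). In (2), the vector $y=\Delta(\omega,u)$ satisfies $|y|\leq2K$, and $|\gamma(h)-hy|_\Tb\leq K^4\rho$ at some point $h\geq h_0$ of such a grid. For each $h$ this confines $y$ to $K^C$ balls of radius $K^4\rho/h$. Summing over $h$, we find that $y$ lies in a set $Y$ with $|Y|\leq K^C(\rho/h_0)^{d-1}$.

The image of $\mathrm d\omega\dd u$ on $\{|u|\leq 2K\}$ under $\Delta$ is rotation invariant. For fixed $\omega$, $|\Delta|$ is the length of the projection of $u$ on a nonzero subspace, so it has density at most $K^C$. The image therefore has density at most $K^C|y|^{1-d}$, and gives $Y$ mass at most $K^C|Y|^{1/d}$. Finally $(d-1)/d\geq1/2$.
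\end{proof}

\begin{lemma}\label{lem.virial}
For at most $K$ hard spheres with speeds at most $K$, the impulses of all collisions in a time interval of length at most $T$ have sum at most $K^C$.
\end{lemma}

\begin{proof}
Let $\psi$ be even, $\Zb^d$-periodic, smooth outside $\Zb^d$, and equal to $|x|$ for $|x|\leq1/4$. Then $\psi+C|x|^2$ is convex on $\Rb^d$. The quantity
\[
V=\sum_{a<a'}(v_a-v_{a'})\cdot\nabla\psi(x_a-x_{a'})
\]
satisfies $|V|\leq CK^3$, and $\dot V\geq-CK^4$ between collisions. A collision with $x_a-x_{a'}=\eps\omega$ and impulse $\sigma$ adds $\sigma\omega$ to $v_a$ and subtracts it from $v_{a'}$. By semiconvexity, the jump of $V$ is
\[
2\sigma+\sigma\sum_{a''\neq a,a'}\omega\cdot\big(\nabla\psi(x_a-x_{a''})-\nabla\psi(x_{a'}-x_{a''})\big)\geq(2-CK\eps)\sigma\geq\sigma.
\]
Summing the jumps proves the lemma.
\end{proof}

\subsection{The expansion in one layer}
Let $G$ be a symmetric function of $k+b$ states, bounded by a multiple of $e^{-\beta\sum|v_i|^2}$. Define
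\[
Q_{k,b}G(\vz)=\alpha^b\int\Sigma\,G(\pi(0))\dd\pi_{\vz},
\]
where the integral is over real one-layer histories with $k$ roots and $b$ steps. For $k=0$ let $Q_{0,0}$ be the identity and $Q_{0,b}=0$ for $b\geq1$. The true correlation functions satisfy such a bound, with a constant depending on $\eps$, because $N$ is bounded and energy is conserved.

Let $\nu_{k,b}(\vz')$ be the number of these histories with $\pi(0)=\vz'$. By Lemma \ref{lem.jac},
\begin{equation}\label{eq.nu}
\mu^b\int\nu_{k,b}\,|G|=\alpha^b\int|\Sigma|\,|G(\pi(0))|\dd\pi<\infty.
\end{equation}

\begin{proposition}\label{prop.layer}
(1) We have $\|Q_{k,b}G\|_{L^1}\leq(2\mu)^b\|G\|_{L^1}$.

(2) Let $\ell\in[L]$, $B=B_\ell$ and $\Xi=\eps^{-4dB}$. Put
\[
D_{k,B'}=f_k(\ell\tau)-\sum_{b<B'}Q_{k,b}f_{k+b}((\ell-1)\tau),\qquad X_{k,b}=\mu^b\int\min(\nu_{k,b},\Xi)\,f_{k+b}((\ell-1)\tau).
\]
Then for $1\leq k\leq B$ and $0\leq B'\leq B$,
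\[
\|D_{k,B'}\|_{L^1}\leq\sum_{b=B'}^{2B^3}X_{k,b}+\Xi\sum_{b=B^2}^{2B^2}X_{1,b}+\frac\Xi{(B^2)!}.
\]
\end{proposition}

\begin{proof}
Translate the layer to $[0,\tau]$. Let $Z$ be a configuration of $N$ spheres at time $0$, and $Z(t')$ its evolution. We discard the null set of $Z$ for which some system, obtained from $Z$ by repeatedly evolving for a rational time and deleting particles, has a singular flow. All sums below are then finite. Fix a function $\phi$ of $k$ states with $|\phi|\leq1$, and let $\Phi(Z)$ be its sum over the ordered $k$-tuples of distinct particles of $Z$.

\emph{Step 1: a pathwise identity.} Call a real history, stopped at time $t'$, \emph{realized} if $\pi(t')$ is a tuple of distinct particles of $Z(t')$. Let $P_b(t')$ be the sum of $\operatorname{sgn}(\Sigma)\phi(\vz)$ over the realized histories with $b$ steps. For $b\geq1$, let $R_b$ be the same sum over the histories with $b$ steps that are stopped, and realized, immediately after their last step. Let $R_0=P_0(\tau)=\Phi(Z(\tau))$.

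As $t'$ decreases, $P_b(t')$ can change only at a collision of $Z$. There, three things happen.
\begin{itemize}
\item Histories already following both or neither of the two colliding particles remain realized.
\item Histories whose $b$-th step is this collision appear. Over all collisions, they make up $R_b$ if $b\geq1$.
\item Histories following exactly one of the two particles disappear if they were realized just above the collision, and appear if they are realized just below it. Add the other particle as step $b+1$. This step is a gain in the first case and a loss in the second, and each term of $R_{b+1}$ arises once in this way.
\end{itemize}
Hence $P_b(0)=R_b-R_{b+1}$, and so
\begin{equation}\label{eq.path}
\Phi(Z(\tau))=\sum_{b<B'}P_b(0)+R_{B'}\qquad\text{for all }B'\geq0.
\end{equation}

\emph{Step 2: crude bounds.} For $Y\subseteq Z$, let $P(Y)$ be the sum of $\operatorname{sgn}(\Sigma)\phi(\vz)$ over the histories for which $\pi(0)$ is an ordering of $Y$. For $B'>N$, \eqref{eq.path} reads $\Phi(Z(\tau))=\sum_{Y\subseteq Z}P(Y)$. The same holds for each subconfiguration evolving alone, so M\"obius inversion gives
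\[
P(Y)=\sum_{Y'\subseteq Y}(-1)^{|Y\setminus Y'|}\Phi(Y'(\tau)),\qquad\text{hence}\qquad|P(Y)|\leq2^b(k+b)!\quad\text{if }|Y|=k+b.
\]
By Lemma \ref{lem.jac} and symmetry, $\int\phi\,Q_{k,b}G=\frac{\mu^b}{(k+b)!}\int PG$. This proves (1). We also get $|P_b(0)|\leq2^bN^{k+b}$. For $k,B'\leq B$, \eqref{eq.path} and $N\leq C\eps^{-d}$ now give
\begin{equation}\label{eq.crude}
|R_{B'}|\leq(4N)^{2B}\leq\Xi.
\end{equation}

\emph{Step 3: backward clusters.} Attach to each particle a cluster, equal at time $0$ to that particle alone. Running forward, replace the clusters of two colliding particles by their union, and leave all other clusters unchanged. Call $Z$ \emph{bad} if some cluster has more than $B^2$ elements by time $\tau$.

A history realized at time $t'$ extends to a history realized at time $0$: follow its particles backward in $Z$, and add each new collision partner by a gain step. The particles used form the union of the clusters, at time $t'$, of the particles we started from.

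If $Z$ is not bad, this extension maps the terms of $R_{B'}$ injectively to histories realized at time $0$ with $B'\leq b\leq2B^3$. If $Z$ is bad, the earliest cluster to exceed $B^2$ elements has at most $2B^2$. Let its particle fly freely up to time $\tau$ and take it as a single root. We obtain a history realized at time $0$ with $B^2\leq b\leq2B^2$. Together with \eqref{eq.crude}, this shows
\[
|R_{B'}|\leq\sum_{b=B'}^{2B^3}\sum_{\vz'}\min(\nu_{k,b}(\vz'),\Xi)+\Xi\,\one_{\mathrm{bad}},\qquad\one_{\mathrm{bad}}\leq\sum_{b=B^2}^{2B^2}\sum_{\vz'}\min(\nu_{1,b}(\vz'),\Xi),
\]
where $\vz'$ runs over tuples of distinct particles of $Z$ of the appropriate length.

By \eqref{eq.cor}, \eqref{eq.path} and Lemma \ref{lem.jac}, $\int\phi\,D_{k,B'}=\mu^{-k}\Eb R_{B'}$. If $\mu\geq1$, then $\mu^{-k}\Pb(\mathrm{bad})\leq\sum_{b=B^2}^{2B^2}X_{1,b}$. If $\mu<1$, then $\mu^{-k}\Pb(\mathrm{bad})\leq\mu^{-k}\Pb(N\geq B^2)\leq1/(B^2)!$. Taking the supremum over $\phi$ proves (2).
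\end{proof}

\subsection{The main proposition}
\begin{proposition}\label{prop.main}
For every frame of size $S\leq K$ and every $m\geq1$,
\[
\Pref(\Ec_m)\leq C^S\eps^c\lambda^{-cm}.
\]
\end{proposition}

\section{Proof of Proposition \ref{prop.main}}\label{sec.enc}

Fix the frame. We may assume $m\leq S$. Since $\Pref(E>K^2)\leq C^Se^{-\beta K^2/4}\leq\eps\lambda^{-K}$, we restrict all events in this section to $E\leq K^2$. Then all speeds are at most $K$, and $|u_j|\leq2K$.

Replacing the variables $w_j$ by $u_j$ is a succession of shears, so it preserves Lebesgue measure. Each continuous variable ranges over a set of measure at most $K^C$, and $\Pref$ has density at most $K^{CS}$. Whenever a factor $K^{CS}$ is affordable, we may therefore use Lebesgue measure, and we may fix the parents, the signs of the $\sigma_j$, and any $O(S)$ further labels of lines or steps.

Set
\[
\delta=\eps^{1-1/(2d)},\qquad r=10K\delta.
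\]
Step $j$ is \textbf{rushed} if $t_j-t_{j+1}<\delta$, where $t_{b+1}=0$. A line is \textbf{crowded} at step $j$ if it is active just before that step and lies, at time $t_j$, within distance $r$ of another such line.

The relative velocity $u'$ of child and parent after step $j$ satisfies $u'\cdot\omega_j\leq0$. Thus, if they move freely, they \emph{separate}:
\begin{equation}\label{eq.separate}
|\eps\omega_j-hu'|_\Tb>\eps\qquad\text{for }0<h\leq\delta,
\end{equation}
outside the null set $u_j=0$. This gives the following observation.
\begin{itemize}
\item[$(\star)$] If step $j$ is not rushed and its parent is not crowded, then neither parent nor child has an encounter at a time in $(t_j-\delta,t_j]$.
\end{itemize}
Indeed, this interval contains neither another step nor the time $0$. All other active lines stay farther than $r-\eps-2K\delta>2\eps$ from the pair, so the pair moves freely and \eqref{eq.separate} applies.

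\subsection{One encounter}
\begin{lemma}\label{lem.one}
We have $\Pref(\Ec_1)\leq\eps^{1/(5d)}$.
\end{lemma}

\begin{proof}
Turn all lines into ghosts, keeping the same variables. If the resulting history has no encounter, it coincides with the original one. So we may assume that all lines are ghosts.

For a pair of roots, \emph{forecast} their relative position by extending it linearly from time $\ell\tau$. Whenever a step creates a member of a pair of active lines, or changes its velocity, make a new linear forecast for that pair. The relative position of a pair always equals its latest forecast. Exclude the following events.
\begin{enumerate}
\item Two of the times $t_1,\dots,t_b,0$ are within $\eps^{1/2}$ of each other. The unordered times are independent with densities at most $L$, so this has measure at most $K^C\eps^{1/2}$.
\item The initial forecast of a pair of roots comes within $r$ of $0$. By Lemma \ref{lem.tube}(1), this has measure at most $K^Cr^{d-1}$.
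\item A forecast made at a step $j$ comes within $2\eps$ of $0$ after a delay $h\geq\delta$, or within $r$ of $0$ after a delay $h\geq\eps^{1/2}$.
\end{enumerate}
To estimate (3), condition on the times, the roots, the earlier steps and $a_j$. For each sign of $\sigma_j$, the forecast is $\gamma(h)-h\Delta(\omega_j,u_j)$ up to an error $\eps$, with $\gamma$ fixed and affine. The pair $(\omega_j,u_j)$ has bounded density. Apply Lemma \ref{lem.tube}(2) with $(\rho,h_0)=(3\eps,\delta)$ and $(2r,\eps^{1/2})$, and sum over steps and pairs. The three events have total measure at most $K^C\eps^{1/(4d)}\leq\eps^{1/(5d)}$.

Outside these events no step is rushed and no line is ever crowded. An encounter would have to follow, by less than $\delta$, the step that made the relevant forecast. This contradicts $(\star)$.
\end{proof}

\subsection{Many crowded lines}
\begin{lemma}\label{lem.crowd}
For $p\geq1$, the event that at least $p$ lines are crowded at one and the same step has $\Pref$-measure at most $K^{CS}\eps^{p/20}$.
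\end{lemma}

\begin{proof}
Fix the parents, the signs, the index $b'+1$ of the step in question, and its time $t^*$. Let $\mathcal A$ be the set of histories stopped at $t^*$ after $b'$ steps, with energy at most $K^2$ and at least $p$ crowded lines. It suffices to show $|\mathcal A|\leq K^{CS}\eps^{p/20}$. Let $\Sigma$ refer to the first $b'$ steps. Integrating in the $u_j$ gives $\int_{\mathcal A}|\Sigma|^{-1/2}\leq K^{CS}$, and H\"older's inequality gives
\[
|\mathcal A|\leq\Big(\int_{\mathcal A}\Sigma^2\Big)^{1/5}\Big(\int_{\mathcal A}|\Sigma|^{-1/2}\Big)^{4/5}.
\]
So it is enough to prove
\begin{equation}\label{eq.crowd}
\int_{\mathcal A}\Sigma^2\dd\pi\leq K^{CS}\eps^{p/4}.
\end{equation}

\emph{Step 1: forward reconstruction.} In the rest of this proof we run forward from time $t^*$. The frame and the parents determine which lines are real in each layer. To recover a history from $\vz'=\pi(t^*)$, we only need to know when each child is deleted.

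For $j\leq b'$, a \emph{hit} is a time in the layer of step $j$ at which the lines $k+j$ and $a_j$ are at distance $\eps$ and approaching. Its impulse is their normal relative speed. Given numbers $\xi_1,\dots,\xi_{b'}\geq0$, use the following rule.
\begin{quote}
Delete line $k+j$ at the earliest hit at which the sum of the impulses of its hits, the current one included, exceeds $\xi_j$. At that hit, scatter the parent if step $j$ is a gain, and leave it undeflected otherwise.
\end{quote}
For a given history, step $j$ is a hit of impulse $|\sigma_j|$. The vectors $\xi$ for which the rule reproduces this history therefore form a box with sides $|\sigma_j|$, of volume $|\Sigma|$.

This box lies in $[0,K^C]^{b'}$. For a real pair this follows from Lemma \ref{lem.virial}, applied between consecutive steps. For a ghost pair the relative motion has at most $K$ straight pieces, and each piece has at most $CKT$ hits, of impulse at most $2K$.

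Let $Y_\xi$ be the set of $\vz'$ from which the rule produces a history in $\mathcal A$. Each $(\xi,\vz')$ produces at most one history. Write one factor $|\Sigma|$ as an integral in $\xi$, and use the other in Lemma \ref{lem.jac}. We get
\begin{equation}\label{eq.Yxi}
\eps^{(d-1)b'}\int_{\mathcal A}\Sigma^2\dd\pi\leq K^{CS}\sup_\xi|Y_\xi|.
\end{equation}

\emph{Step 2: the volume of $Y_\xi$.} Given $\vz'\in Y_\xi$, we build a forest on the $k+b'$ lines. Since $p$ lines are crowded, we can begin with a forest of $p'=\lceil p/2\rceil$ edges, each joining lines within distance $r$ at time $t^*$. Now run forward. Whenever two undeleted lines in different components come within distance $\eps$, join them by an edge, treating ties one at a time. Each child ends in the component of its parent. So at most $k$ components remain, and at least $b'-p'$ edges have been added.

Fix the ordered list of edges and all velocities in $\vz'$, at a cost $K^{CS}$. As position variables use the differences $y_e$ at time $t^*$ along the edges, and one position in each component. This change of variables preserves measure on the torus. Each of the first $p'$ differences lies in a ball of radius $r$.

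Consider an added edge $e$, and fix the differences along all previous edges. Each of the two components joined by $e$ is then known at time $t^*$ up to translation. Up to the moment when $e$ is added, neither has interacted with an outside line, so each evolves by itself under the rule. The rule commutes with translations. The relative position of the two endpoints of $e$ is thus $y_e+\gamma(t')$, where $\gamma$ is a $2K$-Lipschitz curve determined by the previous differences. By Lemma \ref{lem.tube}(1), $y_e$ lies in a set of volume at most $K^C\eps^{d-1}$.

Integrate the differences in reverse order. Since $\delta^d=\eps^{d-1/2}$, we find
\[
|Y_\xi|\leq K^{CS}\,r^{dp'}\eps^{(d-1)(b'-p')}\leq K^{CS}\eps^{(d-1)b'}\eps^{p'/2}.
\]
With \eqref{eq.Yxi}, this proves \eqref{eq.crowd}.
\end{proof}

\subsection{Disjoint families}
\begin{definition}[Families]
Step $j$ has two \textbf{branches}, one for $a=a_j$ and one for $a=k+j$. The branch of $a$ is the smallest set of lines that contains $a$, and contains the child of each step $j'>j$ whose parent it contains.

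The \textbf{family} of a gain step is the union of its two branches. The family of a loss step is the branch of its child. The family of a root is its tree. The step or root in question is the \textbf{seed}, and the family \textbf{starts} at time $t_j$ or $\ell\tau$ respectively. The \emph{steps of a family} are its seed, if that is a step, and all later steps whose parent is in the family. The \emph{encounters of a family} are those involving one of its lines from its start on.

A family is \textbf{regular} if none of its steps is rushed, and its seed is either a root or a step whose parent is not crowded.
\end{definition}

A family contains the children of its steps, so disjoint families have disjoint sets of steps.

\begin{lemma}\label{lem.families}
For $q\geq1$, the event that there are $3q$ pairwise disjoint regular families, each having an encounter, has $\Pref$-measure at most $K^{CS}\eps^{q/(4d)}$.
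\end{lemma}

\begin{proof}
For each family choose a first encounter. It involves a line $a$ of the family and a \emph{partner} $a'$. If the partner belongs to another of the $3q$ families, draw an arrow to that family. A graph with out-degrees at most one is $3$-colorable. We can thus select $q$ families, each of whose partners lies either in the family itself or in none of the selected families.

Number them $\Fc_1,\dots,\Fc_q$ so that the times of the chosen encounters satisfy $t_1^*\geq\dots\geq t_q^*$. At a cost $K^{CS}$, fix the parents, the signs, the ordered seeds and the pairs $(a,a')$. We use the variables $\vz$ and $(t_j,\omega_j,u_j)$.

\emph{Step 1: pivots.} We assign to each $\Fc_i$ one variable, its \emph{pivot}.
\begin{enumerate}
\item[(a)] If $a'\in\Fc_i$, let $j$ be the step of $\Fc_i$ that has $a$ in one branch and $a'$ in the other. The pivot is $(\omega_j,u_j)$.
\item[(b)] If $a'\notin\Fc_i$ and the seed is a step $j$, the pivot is $(\omega_j,u_j)$.
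\item[(c)] If $a'\notin\Fc_i$ and the seed is a root, the pivot is the position of that root.
\end{enumerate}
In (a) and (b) we have $t_j-t_i^*\geq\delta$. In (b) this follows from $(\star)$. In (a), suppose it fails. As $j$ is not rushed, $t_i^*>0$ and $a,a'$ are the parent and child of step $j$. They move freely until $t_i^*$, which contradicts \eqref{eq.separate}.

\emph{Step 2: the constraint on one pivot.} Fix all variables except the pivots of $\Fc_i,\dots,\Fc_q$. We claim that the pivot of $\Fc_i$ is then confined to a set of measure at most $K^C\eps^{1/(4d)}$, which does not depend on the pivots of $\Fc_{i+1},\dots,\Fc_q$.

None of $\Fc_i,\dots,\Fc_q$ has an encounter before time $t_i^*$ is reached. Erasing these families from their starts on therefore leaves all other trajectories unchanged until $t_i^*$. The erased construction uses only fixed variables. In cases (b) and (c) it contains the partner. So, until $t_i^*$, the partner follows a fixed $K$-Lipschitz curve.

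In case (b), the erased construction also gives the state of $a_j$ on reaching $t_j$. Indeed, $a_j$ cannot belong to a selected family that started earlier, because that family would then contain $k+j\in\Fc_i$.

Until $t_i^*$, the lines of $\Fc_i$ move freely between steps. The velocity of a line in a branch is the initial velocity of that branch plus terms \eqref{eq.Delta} from later steps of $\Fc_i$. These terms are fixed, because we use the relative velocities $u_{j'}$ as variables. In cases (a) and (b), the relative position of $a$ and $a'$ at time $t_j-h$ is therefore
\[
\pm\big(\gamma(h)-h\Delta(\omega_j,u_j)\big)
\]
up to an error $\eps$. Here $\gamma$ is a fixed $K^3$-Lipschitz curve and $\Delta$ is one of the maps \eqref{eq.Delta}. Lemma \ref{lem.tube}(2) with $(\rho,h_0)=(3\eps,\delta)$ proves the claim. In case (c), the pivot translates $\Fc_i$ rigidly, and Lemma \ref{lem.tube}(1) gives the better bound $K^C\eps^{d-1}$.

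Integrating the pivots of $\Fc_q,\dots,\Fc_1$ in this order, and then the other variables, proves the lemma.
\end{proof}

\subsection{Conclusion of the proof}\label{sec.conclusion}
We show that
\begin{equation}\label{eq.weak}
\Pref(\Ec_m)\leq C^S\lambda^{-m/40}.
\end{equation}
Since $\Ec_m\subseteq\Ec_1$, the geometric mean of \eqref{eq.weak} and Lemma \ref{lem.one} then gives Proposition \ref{prop.main}.

If $m\leq\lambda^{1/2}$, then \eqref{eq.weak} follows from Lemma \ref{lem.one}. If $S\geq m\log\lambda$, it is trivial. So assume $m>\lambda^{1/2}$ and $S<m\log\lambda$, and set
\[
p=\lceil m\lambda^{-1/4}\rceil,\qquad q=\lceil m\lambda^{-1/3}\rceil.
\]
By \eqref{eq.param}, $K^{CS}\eps^{cq}\leq\exp(Cm\lambda^{1/2}\log\lambda-cm\lambda^{2/3})\leq\lambda^{-m}$. We may therefore discard the following three events.
\begin{enumerate}
\item At least $q$ steps are rushed. Integrating $t_1,t_2,\dots$ in order shows that this has measure at most $K^{CS}\delta^q$.
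\item At least $p$ lines are crowded at some step (Lemma \ref{lem.crowd}).
\item There are $3q$ disjoint regular families with encounters (Lemma \ref{lem.families}).
\end{enumerate}

Call a step \textbf{unsafe} if its parent is crowded, or was the parent or child in one of the preceding $p$ steps. Otherwise call it \textbf{safe}. The set of unsafe choices for $a_j$ is determined by the times, the roots and the earlier steps. Outside event (2) it has at most $3p$ elements.

Each layer has at most $m/(8L)$ steps with $M_j\leq m/(8L)$, so there are at most $m/8$ such steps in total. Consider any other step $j$. Given the times, the roots and the earlier steps, the conditional probability that fewer than $p$ lines are crowded and step $j$ is unsafe is at most $24pL/m\leq\lambda^{-1/5}$. By a union bound over sets of steps, we may also discard, at a cost $2^S\lambda^{-m/40}$, the event that
\begin{enumerate}
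\item[(4)] at least $m/4$ steps are unsafe.
\end{enumerate}

It remains to see that nothing is left of $\Ec_m$. Take a history in $\Ec_m$ outside events (1) and (4). We find $4q$ disjoint families with encounters, whose seeds are roots or safe steps.

If at least $m/2$ roots have encounters, take their trees. Otherwise at least $m/4$ lines with encounters are born at safe steps. Divide the steps into at most $2S/p$ blocks of at most $p$ consecutive steps. Some block contains at least $mp/(8S)\geq4q$ of these births. Let $j<j'$ be two of them. Every line that lies in a branch of $j$ and exists before step $j'$ was parent or child in one of the steps $j,\dots,j'-1$. As $j'$ is safe, its parent is in neither branch of $j$. So the families of $j$ and $j'$ are disjoint.

Fewer than $q$ of these $4q$ families have a rushed step. The others are regular, so the history belongs to event (3). This proves \eqref{eq.weak} and Proposition \ref{prop.main}. \qed

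\section{Proof of Theorem \ref{th.main}}\label{sec.proof}

\textbf{Part 1: The factorized profile.} Put $F_0=n_0$. For $\ell\in[L]$ define, using ghost one-layer histories with $k$ roots and $b$ steps,
\[
\Gamma^\ell_{k,b}(\vz)=\alpha^b\int\Sigma\,F_{\ell-1}^{\otimes(k+b)}(\pi(0))\dd\pi_{\vz},\qquad F_\ell=\sum_{b\geq0}\Gamma^\ell_{1,b},
\]
and $\Gamma^\ell_{0,b}=\one_{b=0}$. Let $\beta_\ell=2\beta-\ell\beta/L$. We claim that, for almost every $(x,y,v)$,
\begin{equation}\label{eq.F}
|F_\ell(x,v)-n(\ell\tau,y,v)|\leq4^\ell A(\eps+|x-y|_\Tb)e^{-\beta_\ell|v|^2},\qquad|F_\ell(x,v)|\leq2Ae^{-\beta_\ell|v|^2}.
\end{equation}
By Lebesgue differentiation the first bound then holds also for $y=x$. Since $4^L\eps\leq1$, it implies the second. For $\ell=0$ it follows from \eqref{eq.decay}.

Assume \eqref{eq.F} for $\ell-1$. Iterating Duhamel's formula for \eqref{eq.boltz} expresses $n(\ell\tau)$ by the same series as $F_\ell$, with $\eps$ replaced by $0$ and $F_{\ell-1}$ by $n((\ell-1)\tau)$. Indeed, the remainder after $b$ iterations is at most $2A(C\kappa)^b$, by \eqref{eq.decay} and Lemma \ref{lem.gauss}(1).

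Corresponding histories in the two series have the same velocities, and their positions differ by at most $|x-y|_\Tb+b\eps$. Replace the $b+1$ factors one at a time and apply Lemma \ref{lem.gauss}(1). The constant in the first bound is multiplied by at most $2\sum_b(b+1)^2(C\kappa)^b\leq4$. This proves \eqref{eq.F}.

Ghost trees do not interact, so interleaving their steps gives the identity below. The bound follows from Lemma \ref{lem.gauss}(1).
\begin{equation}\label{eq.Gamma}
F_\ell^{\otimes k}=\sum_{b\geq0}\Gamma^\ell_{k,b},\qquad\|\Gamma^\ell_{k,b}\|_{L^1}\leq(CA)^k(C\kappa)^b\leq\eps^{-k}8^{-b}.
\end{equation}

\medskip
\textbf{Part 2: Correlation errors.} For a function $F$ of one state and a sequence $g=(g_k)_{k\geq0}$ of symmetric functions, write
\[
(F*g)_k(\vz)=\sum_{H\subseteq[k]}g_{|H|}(\vz_H)\prod_{i\notin H}F(z_i).
\]
The \textbf{correlation errors} are $g^\ell=(-F_\ell)*f(\ell\tau)$. Equivalently, $f(\ell\tau)=F_\ell*g^\ell$.

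We first bound $g^0$. Given $\vz=(z_1,\dots,z_k)$, let $I$ be the set of $i$ such that $x_i$ is farther than $2\eps$ from all other $x_j$, and put $\iota(\vz)=|I|$. Insert \eqref{eq.initial} in the definition of $g_k^0$. The factors $\one_{\Dc_{|H|}}(\vz_H)$ do not depend on $H\cap I$. Summing over $H\cap I$ therefore produces $\prod_{i\in I}(\chi(x_i)-1)$ inside the expectation.

This product vanishes unless each of $|I|$ disjoint balls of radius $\eps$ contains a particle. By \eqref{eq.cor} and \eqref{eq.initial}, that event has probability at most $(C\mu A\eps^d)^{|I|}\leq\eps^{|I|/2}$. Hence
\begin{equation}\label{eq.g0}
|g^0_k|\leq2^k\eps^{\iota/2}\,n_0^{\otimes k}.
\end{equation}

Next we define truncated versions of $g^\ell$ and $f(\ell\tau)$. For a sequence $G=(G_k)_{k\geq0}$, set
\[
(\Tc_\ell G)_k(\vz)=\sum_{J\subseteq[k]}(-1)^{k-|J|}\sum_{b+b'<B_\ell}\Gamma^\ell_{k-|J|,b'}(\vz_{[k]\setminus J})\,\big(Q_{|J|,b}G_{|J|+b}\big)(\vz_J),
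\]
and let
\[
\widetilde g^{\,0}=g^0,\qquad\widetilde f^{\,\ell}=F_\ell*\widetilde g^{\,\ell},\qquad\widetilde g^{\,\ell}=\Tc_\ell\widetilde f^{\,\ell-1}.
\]
These functions are symmetric, and $\widetilde g^{\,\ell}_0=1$. By Lemma \ref{lem.gauss}(1), each $\widetilde g^{\,\ell}_k$ is bounded by a multiple of $e^{-\beta_\ell\sum|v_i|^2}$, so all integrals converge absolutely.

\medskip
\textbf{Part 3: The cancellation.} In the definition of $\widetilde g^{\,\ell}$, interleave the real and ghost steps and expand $\widetilde f^{\,\ell-1}$. This gives
\begin{equation}\label{eq.rec}
\widetilde g^{\,\ell}_k(\vz)=\sum_{b<B_\ell}\sum_{J\subseteq[k]}\sum_{H\subseteq[k+b]}(-1)^{k-|J|}\alpha^b\int\one_{\{H\text{ is real}\}}\,\Sigma\ \widetilde g^{\,\ell-1}_{|H|}(\vz'_H)\prod_{a\notin H}F_{\ell-1}(z'_a)\dd\pi_{\vz}.
\end{equation}
Here $\pi$ is a one-layer history placed in layer $\ell$, with real roots $J$ and final state $\vz'$.

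Call a root \textbf{idle} if its tree contains no line of $H$ and has no encounter in this layer. Switching an idle tree between real and ghost changes no trajectory. It therefore preserves admissibility, the set of idle roots and the integrand, and it reverses the sign $(-1)^{k-|J|}$. Switching the idle root with the smallest label is thus a sign-reversing involution. We may restrict \eqref{eq.rec} to histories with no idle root.

\medskip
\textbf{Part 4: Summing over frames.} We prove that, for $\ell\in[L]$ and $k\geq1$,
\begin{align}
\|\widetilde g^{\,\ell}_k\|_{L^1}&\leq\eps^c\lambda^{-ck}&&\text{if }k\leq B_\ell,\label{eq.small}\\
\mu^b\int\nu_{k,b}\,|\widetilde f^{\,\ell-1}_{k+b}|&\leq\eps^{-k}8^{-b}&&\text{if }k+b\leq B_\ell^4.\label{eq.tail}
\end{align}
All frames that occur have size at most $B_1^4+LB_1\leq K$.

Iterate the restricted formula \eqref{eq.rec} down to time $0$, and use \eqref{eq.F} and \eqref{eq.g0}. Each line contributes exactly one factor bounded by $2Ae^{-\beta|v|^2}$, at its final velocity. Hence
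\begin{equation}\label{eq.frames}
\|\widetilde g^{\,\ell}_k\|_{L^1}\leq\sum_{\text{frames}}2^{|H_0|}\int\alpha^b(2A)^S|\Sigma|\,e^{-\beta E}\,\Psi\dd\pi,\qquad\Psi=\eps^{\iota/2}\,\one_{\{\text{no layer has an idle root}\}}.
\end{equation}
The frames have height $\ell$, $k$ roots and $b_i<B_i$. The roots of layer $i$ are the lines of $H_i$, and $\iota$ is evaluated on the lines of $H_0$ at time $0$.

Let $m=\max_i|H_i|\geq k$, attained at some index $i$. If $\Psi\neq0$, then below time $i\tau$ each line of $H_i$ has a descendant, possibly itself, that has an encounter or belongs to $H_0$. A line of $H_0$ either has an encounter at time $0$ or is counted by $\iota$. Distinct lines of $H_i$ have disjoint sets of such descendants. So either $\iota\geq m/2$ or $\pi\in\Ec_{\lceil m/2\rceil}$. By Proposition \ref{prop.main},
\[
\Big(\int\Psi^2\dd\Pref\Big)^{1/2}\leq\big(\eps^{m/2}+\Pref(\Ec_{\lceil m/2\rceil})\big)^{1/2}\leq C^S\eps^c\lambda^{-cm}.
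\]
There are at most $2^b4^{\sum_i|H_i|}$ frames with given numbers $b_i$ and $|H_i|$. By Lemma \ref{lem.gauss}(2), their total contribution to \eqref{eq.frames} is at most
\begin{equation}\label{eq.contrib}
A^k\,C^{\sum_i|H_i|}\,(C\kappa)^{\sum_ib_i}\,\eps^c\lambda^{-cm}.
\end{equation}
The sum over the $b_i$ costs at most $2^L$. For given $m$ there are at most $(m+1)^L$ choices of the $|H_i|$, their sum is at most $2Lm$, and $A^k\leq L^m$. Therefore
\[
\|\widetilde g^{\,\ell}_k\|_{L^1}\leq\eps^c\sum_{m\geq k}\big(C^L\lambda^{-c}\big)^m.
\]
For $\kappa$ small, $C^L\leq\lambda^{c/2}$ by \eqref{eq.param}. This gives \eqref{eq.small}, with a smaller $c$.

For \eqref{eq.tail}, use \eqref{eq.nu}, write $\widetilde f^{\,\ell-1}=F_{\ell-1}*\widetilde g^{\,\ell-1}$, and expand in the same way. We obtain the right side of \eqref{eq.frames} with two changes. The top layer is real and has the prescribed number $b$ of steps, and idle roots are allowed in it.

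Take now $m=\max_{i<\ell}|H_i|$. Then \eqref{eq.contrib} holds without the factor $\eps^c$; for $m=0$ we simply use $\Psi\leq1$. Summing as before bounds the left side of \eqref{eq.tail} by
\[
(CA)^k(C\kappa)^b\,2^L\sum_{m\geq0}\big(C^L\lambda^{-c}\big)^m\leq\eps^{-k}8^{-b}.
\]

\medskip
\textbf{Part 5: Removing the truncation.} We prove by induction on $\ell$ that
\begin{equation}\label{eq.ind}
\|g^\ell_k-\widetilde g^{\,\ell}_k\|_{L^1}\leq2^{-B_\ell}\qquad\text{for }k\leq B_\ell^{1/2}.
\end{equation}
This is trivial for $\ell=0$. Let $\ell\geq1$ and $B=B_\ell$, and recall that $\lambda\leq B^{1/4}$, $B_{\ell-1}=B^8$ and $\mu\leq\eps^{-d}$. The induction hypothesis and \eqref{eq.F} give
\begin{equation}\label{eq.previous}
\|f_j((\ell-1)\tau)-\widetilde f^{\,\ell-1}_j\|_{L^1}\leq(CA)^j2^{-B^8}\leq2^{-B^7}\qquad\text{for }j\leq B^4.
\end{equation}
Use the notation of Proposition \ref{prop.layer}. By \eqref{eq.tail} and \eqref{eq.previous},
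\[
X_{j,b}\leq\eps^{-j}8^{-b}+\mu^b\,\Xi\,2^{-B^7}\leq2\eps^{-j}8^{-b}\qquad(1\leq j\leq B,\ b\leq2B^3).
\]
Since $\log\Xi\leq4dB^{5/4}$, Proposition \ref{prop.layer}(2) yields
\[
\|D_{j,B'}\|_{L^1}\leq3\eps^{-j}8^{-B'}\qquad(j\leq B,\ B'\leq B).
\]
This includes $j=0$, where $D_{0,B'}=\one_{B'=0}$.

By \eqref{eq.Gamma} and the definitions of $g^\ell$ and $\Tc_\ell$,
\[
g^\ell_k-\big(\Tc_\ell f((\ell-1)\tau)\big)_k=\sum_{J\subseteq[k]}(-1)^{k-|J|}\sum_{b'\geq0}\Gamma^\ell_{k-|J|,b'}(\vz_{[k]\setminus J})\,D_{|J|,(B-b')_+}(\vz_J).
\]
For $k\leq B^{1/2}$, its $L^1$ norm is at most $3(2/\eps)^k(B+2)8^{-B}\leq4^{-B}$. By Proposition \ref{prop.layer}(1), \eqref{eq.Gamma} and \eqref{eq.previous}, replacing $f((\ell-1)\tau)$ by $\widetilde f^{\,\ell-1}$ on the left costs at most $\eps^{-CB}2^{-B^7}\leq4^{-B}$. This proves \eqref{eq.ind}.

\medskip
\textbf{Part 6: Conclusion.} By \eqref{eq.small} and \eqref{eq.ind},
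\[
\|g^L_k\|_{L^1}\leq2\eps^c\lambda^{-ck}\qquad\text{for }1\leq k\leq\lambda.
\]
In particular $\|F_L\|_{L^1}\leq\|f_1(t)\|_{L^1}+\|g_1^L\|_{L^1}\leq1+2\eps^c$. Since $f(t)=F_L*g^L$, we get for $s\leq\lambda$
\[
\|f_s(t)-F_L^{\otimes s}\|_{L^1}\leq4\eps^c\sum_{k=1}^s\binom sk\lambda^{-ck}\leq4\eps^ce^{\lambda^{1-c}}\leq\eps^{c/2}.
\]
By \eqref{eq.F}, $\|F_L-n(t)\|_{L^1}\leq\eps^{1/2}$, and so $\|F_L^{\otimes s}-n(t)^{\otimes s}\|_{L^1}\leq2s\eps^{1/2}$. Finally, \eqref{eq.decay} gives $\|n(t)^{\otimes s}(1-\one_{\Dc_s})\|_{L^1}\leq Cs^2A\eps^d$. Together these bounds prove \eqref{eq.main} for $t>0$, with $\theta=c/3$, which depends only on $d$.

For $t=0$, \eqref{eq.initial} and the bound $\Pb(\chi(x)=0)\leq\eps^{1/2}$ from Part 2 show that the left side of \eqref{eq.main} is at most $s\eps^{1/2}$. This completes the proof of Theorem \ref{th.main}. \qed

\begin{thebibliography}{99}

\bibitem{Ale75} R. K. Alexander, \emph{The infinite hard-sphere system}, Ph.D. thesis, University of California, Berkeley, 1975.

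\bibitem{APST15} K. Aoki, M. Pulvirenti, S. Simonella and T. Tsuji, Backward clusters, hierarchy and Wild sums for a hard sphere system in a low-density regime, arXiv:1408.6571.

\bibitem{BGS16} T. Bodineau, I. Gallagher and L. Saint-Raymond, The Brownian motion as the limit of a deterministic system of hard-spheres, \emph{Invent. Math.} 203 (2016); arXiv:1305.3397.

\bibitem{BGSS23} T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella, Statistical dynamics of a hard sphere gas: fluctuating Boltzmann equation and large deviations, \emph{Ann. of Math.} 198 (2023); arXiv:2008.10403.

\bibitem{BGSS23b} T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella, Long-time correlations for a hard-sphere gas at equilibrium, arXiv:2012.03813.

\bibitem{BGSS26} T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella, Derivation of the Boltzmann equation from hard-sphere dynamics (after Y. Deng, Z. Hani, and X. Ma), S\'eminaire Bourbaki, no.~1247 (2026); arXiv:2602.04407.

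\bibitem{BC26} Y. Bruned and V. Clarisse, Kruskal-style algorithm for Boltzmann equation molecule reduction, arXiv:2609.38061.

\bibitem{CIP94} C. Cercignani, R. Illner and M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{DHM24} Y. Deng, Z. Hani and X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.

\bibitem{DHM25} Y. Deng, Z. Hani and X. Ma, Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory, arXiv:2503.01800.

\bibitem{DJW26} Y. Deng, N. Jiang and Y. Wu, Long time derivation of the Boltzmann equation from dynamics of short-range potentials, arXiv:2611.20208.

\bibitem{GST14} I. Gallagher, L. Saint-Raymond and B. Texier, \emph{From Newton to Boltzmann: Hard Spheres and Short-range Potentials}, European Mathematical Society, 2014.

\bibitem{GG21} V. I. Gerasimenko and I. V. Gapyak, Propagation processes of correlations of hard spheres, arXiv:2111.13940.

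\bibitem{Hua26} Z. Hua, A periodic long-time Boltzmann--Grad limit in every fixed dimension $d\geq4$, arXiv:2609.29566.

\bibitem{Ill89} R. Illner, On the number of collisions in a hard sphere particle system in all space, \emph{Transport Theory Statist. Phys.} 18 (1989).

\bibitem{Lan75} O. E. Lanford III, Time evolution of large classical systems, in \emph{Lecture Notes in Physics} 38, Springer, 1975, 1--111.

\bibitem{OAI26} OpenAI, The Boltzmann--Grad limit for stable radial potentials on regular kinetic intervals, preprint dated September 23, 2026, \url{https://github.com/openai/math}.

\bibitem{PS15} M. Pulvirenti and S. Simonella, On the evolution of the empirical measure for the hard-sphere dynamics, \emph{Bull. Inst. Math. Acad. Sin.} 10 (2015).

\bibitem{PS17} M. Pulvirenti and S. Simonella, The Boltzmann--Grad limit of a hard sphere system: analysis of the correlation error, \emph{Invent. Math.} 207 (2017); arXiv:1405.4676.

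\bibitem{Ser21} D. Serre, Hard spheres dynamics: weak vs strong collisions, \emph{Arch. Ration. Mech. Anal.} 240 (2021).

\bibitem{Sim14} S. Simonella, Evolution of correlation functions in the hard sphere dynamics, arXiv:1205.2789.

\bibitem{Vas79} L. N. Vaserstein, On systems of particles with finite-range and/or repulsive interactions, \emph{Comm. Math. Phys.} 69 (1979).

\end{thebibliography}
\end{document}
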